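\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cren}{\mathcal R_{\mathrm{cyl}}}
\newcommand{\bC}{\mathbf C}
\newcommand{\bB}{\mathbf B}
\newcommand{\eps}{\epsilon}
\newcommand{\tl}{\tilde}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

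\title[The Siegel horseshoe]{Stability of Siegel disks and the renormalization horseshoe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that cylinder renormalization of Siegel disks has a uniformly hyperbolic horseshoe with one unstable direction. The partial quotients of the rotation number may be bounded by any constant, and the critical point may have any degree.
\end{abstract}

\maketitle

\section{Introduction}

MacKay and Percival \cite{MP} conjectured that the small-scale geometry of Siegel disks is governed by a hyperbolic renormalization horseshoe. For quadratic maps of bounded type, McMullen \cite{McM} proved that renormalizations converge. Yampolsky \cite{Ya2} turned the limits with rotation numbers $[a,a,a,\dots]$ into fixed points of a compact analytic operator, the cylinder renormalization. Using the work of Inou and Shishikura \cite{IS}, he showed that these fixed points are hyperbolic when $a$ is large.

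Later work has gone in two directions. The near-parabolic theory of \cite{IS} covers rotation numbers all of whose partial quotients are large, and Ch\'eritat \cite{Ch} extended it to critical points of higher degree. For small partial quotients and a simple critical point, Gaidashev and Yampolsky \cite{GY} treated the golden mean with the help of a computer. Dudko, Lyubich and Selinger \cite{DLS} then proved hyperbolicity of every periodic point. They expected the same for all rotation numbers of bounded type, but to our knowledge no proof has appeared; see the survey \cite[\S3.7]{Du}. Lim \cite{Li2} proved an analogue of their theorem for periodic points of renormalization of critical quasicircle maps.

In this paper we treat the whole horseshoe of bounded type, in every degree. Fix integers $d\ge2$ and $B\ge2$, and let $\Theta$ be the set of irrationals $[a_1,a_2,\dots]$ with all $a_i\le B$. A {\it Siegel map} is a map $f$, holomorphic near the closure of a bounded quasidisk $\Delta=\Delta_f\ni0$, such that:
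\begin{itemize}
\item $f$ is an automorphism of $\Delta$, with $f(0)=0$ and $f'(0)=e^{2\pi i\theta}$, $\theta\in\Theta$;
\item the only critical point of $f$ in $\bar\Delta$ is $1\in\partial\Delta$, and its local degree is $d$.
\end{itemize}
The basic example is the unicritical polynomial
$$P_\theta(z)=e^{2\pi i\theta}\,\frac{1-(1-z)^d}{d}.$$
Two Siegel maps are {\it hybrid equivalent} if they are conjugate near their closed Siegel disks by a quasiconformal map which is conformal in the disks. For a domain $U\supset\{0,1\}$, let $\bC_U$ be the Banach space of bounded holomorphic functions in $U$ with $f(0)=0$ and $f'(1)=\dots=f^{(d-1)}(1)=0$. Let $\sigma$ denote the shift on $\Sigma=\{1,\dots,B\}^\ZZ$.

\begin{thm}\label{main}
There exist an even number $N$, a finite disjoint union $\bC$ of spaces $\bC_U$, and a continuous map $x\mapsto f_x$ of $\Sigma$ onto a compact set $\Lambda\subset\bC$, such that the cylinder renormalization $\cren$ of order $N$ has the following properties.
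\begin{itemize}
\item[(I)] $f_x$ is a Siegel map with rotation number $\theta(x)=[x_1,x_2,\dots]$.
\item[(II)] $\cren f_x=f_{\sigma^Nx}$, and every bi-infinite orbit in $\Lambda$ comes from exactly one $x\in\Sigma$.
\item[(III)] If $\theta=\theta(x)$, then $\|\cren^kP_\theta-\cren^kf_x\|\le C5^{-k}$ for $k\geq1$. Every Siegel map converges to $\Lambda$ in the same way, after one preliminary cylinder renormalization.
\item[(IV)] $\cren$ is a compact analytic operator from a neighborhood of $\Lambda$ to $\bC$.
\item[(V)] $\Lambda$ is uniformly hyperbolic, with a one-dimensional unstable direction. The hyperplanes $\{v'(0)=0\}$ are invariant, and $D\cren$ has norm at most $1/5$ on them. There are transverse vectors $u_x$, continuous in $x$, with
$$D\cren(f_x)\,u_x=(q_{N-1}\theta-p_{N-1})^{-2}\,u_{\sigma^Nx},$$
where $p_n/q_n$ are the convergents of $\theta=\theta(x)$.
\item[(VI)] The local stable manifold of $f_x$ consists of all nearby maps with the same multiplier at $0$. Each of them is a Siegel map, hybrid equivalent to $f_x$.
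\end{itemize}
\end{thm}

The main step is the following theorem, in which renormalization does not appear.

\begin{thm}\label{stab0}
Let $f\in\bC_U$ be a Siegel map with $\bar\Delta_f\subset U$. Then every $g\in\bC_U$ close enough to $f$ with $g'(0)=f'(0)$ is a Siegel map. It is hybrid equivalent to $f$, and $\bar\Delta_g$ is close to $\bar\Delta_f$.
\end{thm}

For $d=2$ and periodic rotation numbers this is a corollary of hyperbolicity in \cite{DLS}. We prove it first, by a continuity argument among polynomials. The theorem of Shishikura and Zhang \cite{Zh} makes the Siegel property open for polynomials of a given degree, but with bounds that depend on the degree. Rigidity of Siegel maps shows that these bounds cannot deteriorate as long as the polynomial stays uniformly close to $f$ near $\bar\Delta_f$. So all polynomials in a fixed ball around $f$ are Siegel maps with common bounds, and Runge's theorem finishes the proof. Contraction of $\cren$ then follows from a Cauchy estimate, as in the Schwarz Lemma arguments of \cite{AL1}.

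For $d=2$ the rigidity we need is due to McMullen \cite{McM} and Avila and Lyubich \cite{AL2}. Lim \cite{Li1} remarks that their methods extend to higher degree. We need it for all $d$ and with uniform constants, so \S2 gives a proof. The ingredients come from earlier work: complex bounds \cite{Ya1}, a Schwarz Lemma with small errors \cite{dFdM}, the pull-back argument for holomorphic pairs \cite{dF}, and deep points \cite{McM}.

\begin{rem}
Our constants depend on $B$, and we do not prove hyperbolicity for all rotation numbers at once \cite[Conjecture 3.5]{Du}. Dudko, Lim and Lyubich \cite{DLL} have proved rigidity of that larger attractor for $d=2$ and outlined a strategy for its hyperbolicity. As in their paper, it is the space of bi-infinite orbits that we identify with a shift. We do not claim that $x\mapsto f_x$ is injective.
\end{rem}

\section{Preliminary considerations}

\noindent{\bf Some notations.}
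We write $\HH$ for the open upper half-plane, $\LL$ for the closed lower one, $D(x,s)$ for a round disk, and $D^+(x,s)=D(x,s)\cap\HH$. The {\it height} of $\zeta$ is $\Im\zeta$. Constants, including those implicit in $\asymp$, may depend on $d$, $B$ and the bound $K$ introduced below. Any other dependence is indicated.

There is $\kappa>0$ such that, for $\theta\in\Theta$, the points $0,\theta,\dots,j\theta$ are $\kappa/j$-separated in $\RR/\ZZ$, and the first $j$ of them are $1/(\kappa j)$-dense. The numbers $l_n=|q_n\theta-p_n|$ satisfy $l_n\asymp l_n-l_{n+1}\asymp1/q_n\asymp1/q_{n+1}$.

We use the standard compactness, extension and gluing theorems for quasiconformal maps \cite{LV}, and the following distortion property.
\begin{itemize}
\item[(Q)] Let $G$ be a proper quasiregular map of a simply connected plane domain onto $D(y,2s)$, with $G(x)=y$. Then the component of $G^{-1}(D(y,s))$ containing $x$ lies between two disks centered at $x$. The ratio of their radii is bounded in terms of the degree and the dilatation of $G$.
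\end{itemize}
For holomorphic $G$ this is the Koebe theorem for bounded degree. The general case follows from the Stoilow factorization.

\head{Siegel polynomials.}
For a Siegel map $f$ let $\phi_f:\DD\to\Delta_f$ be the Riemann map fixing $0$ and $1$. It conjugates the rotation to $f$. It is determined by the germ of $f$ at $0$: two linearizers differ by a factor $w\mapsto aw$, and the condition $\phi_f(1)=1$ forces $a=1$.

We write $f\in\cS(K)$ if $\phi_f$ extends to a $K$-quasiconformal homeomorphism of $\CC$, and if in the $1/K$-neighborhood of $\bar\Delta_f$ the map $f$ is holomorphic, is bounded by $K$, and has no critical point other than $1$. Every Siegel map lies in some $\cS(K)$. The class $\cS(K)$ is compact: along a subsequence the rotation numbers, the extensions of $\phi_f$ and the maps converge, and the limit is in $\cS(K)$ by the Hurwitz theorem.

\begin{thm}[Douady, Ghys, Herman, \'Swi\c atek; see \cite{Do,Pe}]\label{DG}
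There is $K_P=K_P(d,B)$ such that $P_\theta\in\cS(K_P)$ for all $\theta\in\Theta$.
\end{thm}

Here the usual surgery is applied to $e^{2\pi it}Q$, where $Q$ is the Blaschke product of degree $2d-1$ with local degrees $d$, $d$, $2d-1$ at $0$, $\infty$, $1$. The Herman--\'Swi\c atek bound for this family depends only on $Q$ and $B$.

\begin{thm}[Shishikura, Zhang \cite{Zh}]\label{SZ}
Let $\theta$ be of bounded type and $m\geq2$. There is $K(m,\theta)$ such that the boundary of every fixed Siegel disk with rotation number $\theta$ of a rational map of degree $m$ is a $K(m,\theta)$-quasicircle containing a critical point.
\end{thm}

\head{Pull-backs along the boundary.}
Let $f\in\cS(K)$. Let $\psi:\HH\to\CC\setminus\bar\Delta$ be the universal covering with deck group $\ZZ$ and boundary value $\psi(0)=1$. The relations $\psi(\chi(x))=\phi_f(e^{-2\pi ix})$ and $\chi(0)=0$ define a quasisymmetric homeomorphism $\chi$ of $\RR$. Extend it to $\CC$ by the Beurling--Ahlfors formula and reflection, and set
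$$\Pi(\zeta)=\phi_f(e^{-2\pi i\zeta})\ \text{ on }\LL,\qquad \Pi(\zeta)=\psi(\chi(\zeta))\ \text{ on }\HH.$$
This is a uniformly quasiconformal map $\CC/\ZZ\to\CC^*$. We work modulo $\ZZ$ with the {\it model map} $F=\Pi^{-1}\circ f\circ\Pi$. It is defined up to a definite height, its iterates are uniformly quasiregular, and
$$F(\zeta)=T(\zeta):=\zeta-\theta\quad\text{on }\LL.$$
Its critical point is $0$. We call $T^k(0)$ the {\it critical value of age $k$}. Let $\rho$ be the pull-back by $\chi$ of the hyperbolic metric of $\HH$. The Beurling--Ahlfors extension is bi-Lipschitz in the hyperbolic metric, so $\rho\asymp|d\zeta|/\Im\zeta$.

By compactness of $\cS(K)$ and by (Q), there are $\eta>0$ and $M$ with the following properties.
\begin{itemize}
\item[(P1)] For $x\in\RR$ and $s\le\eta$, the component $W$ of $F^{-1}(D(Tx,s))$ containing $x$ satisfies $D(x,s/M)\subset W\subset D(x,Ms)$. The map $F:W\to D(Tx,s)$ is a homeomorphism, unless the disk contains $T0$. In that case it is a $d$-fold covering branched only at $0$.
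\item[(P2)] The deck transformations $\tau$ of $F$ near $0$ are uniformly quasiconformal, and $|\tau\zeta|\asymp|\zeta|$. Near $0$ the set $F^{-1}(\RR)$ cuts $\HH$ into $d$ sectors mapped to $\HH$, called {\it lakes}, and $d-1$ sectors mapped to $\LL$, called {\it bubbles}. Lakes and bubbles alternate.
\end{itemize}
A {\it step branch} is a branch of $F^{-1}$ on $D^+(Tx,\eta)$ with values in the corresponding $W$. It takes values in $\HH$ and extends continuously to the diameter. By (P1) and (P2):
\begin{itemize}
\item[(P3)] The points of the diameter where a step branch is real form an interval, and $T0$ is not an interior point of it.
\end{itemize}

For $x\in\RR$ put $x_i=T^{-i}x$. Let $W_0(x,s)=D(x,s)$, and let $W_{i+1}(x,s)$ be the component of $F^{-1}(W_i(x,s))$ containing $x_{i+1}$. Then $W_i\cap\LL=T^{-i}(W_0\cap\LL)$. The domain $W_i$ contains $T0$ exactly when $W_0$ contains the critical value of age $i+1$.

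\begin{lem}\label{small}
There are $\delta>0$ and $M$ such that for $j\geq1$, $s\le\delta/j$ and $i\le j$,
$$D(x_i,s/M)\subset W_i(x,s)\subset D(x_i,Ms).$$
Moreover, if $0\le\Im\zeta\le\delta/j$, then $F^i(\zeta)$ is defined for $i\le j$, and
\begin{equation}\label{forward}
|F^i(\zeta)-T^i(\zeta)|\le M\Im\zeta.
\end{equation}
\end{lem}

\begin{proof}
Choose $C_0$ so that $\chi(D^+(x,s))$ lies in the half-disk with diameter $\chi(J)$, where $J=(x-C_0s,x+C_0s)$. Suppose first that $J$ contains no critical value of age at most $j$. Put $J_i=\chi(T^{-i}J)$. For small $\delta$ these intervals are short and disjoint modulo $\ZZ$, so $\sum|J_i|^2\le\max|J_i|$ is small.

In the coordinate $u=\chi(\zeta)$, the step branch $g$ taking $J_i$ to $J_{i+1}$ is holomorphic on a half-disk of definite radius about $\chi(x_i)$. Let $\omega(u,J_i)$ denote harmonic measure in $\HH$. On the bounding half-circle we have $\omega(u,J_i)\le C|J_i|\Im u$. The maximum principle therefore gives
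$$\omega(g(u),J_{i+1})\ge\omega(u,J_i)-C|J_i|\Im u.$$
Where $\omega(u,J_i)\ge1/4$, the loss is $O(|J_i|^2)$. We start with $\omega\ge1/2$, so by induction $\omega\ge1/4$ on all pull-backs of $\chi(D^+(x,s))$. Since $\chi$ is quasisymmetric, $W_i\subset D(x_i,Cs)$.

Now suppose $J$ contains a critical value $v$ of age $k\le j$. For small $\delta$, all the others of age at most $j$ are much farther from $v$ than $s$. Replace $D(x,s)$ by $D(v,(C_0+1)s)$. Apply the first case for $k-1$ steps, then (P1) once, then the first case again. This proves the outer inclusion.

The degree of $F^i$ on $W_i(x,2s)$ is at most $d$, and $F^i=T^i$ on $\LL$. So (Q) gives the inner inclusion. Applying it with $s\asymp\Im\zeta$ gives \eqref{forward}, after adjusting $\delta$ and $M$.
\end{proof}

We often read \eqref{forward} backwards: if $F^i(\zeta)$ has height at least $h$ and $i\le j$, then $\Im\zeta\ge\min(\delta/j,\,h/(M+1))$.

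\begin{lem}\label{bubble}
For every $\eps>0$ there is $R_0$ with the following property. If $\eps/j\le\Im\zeta\le1$, then the $\rho$-ball of radius $R_0$ about $\zeta$ contains a $\rho$-ball of radius $1/R_0$ which enters the interior of $\LL$ in at most $j$ steps. Until then its orbit stays below the height $R_0\Im\zeta$.
\end{lem}

\begin{proof}
Let $k_0=\min(j,\lceil1/\Im\zeta\rceil)$ and $s=\delta/k_0$, so that $s\asymp\Im\zeta$ with constants depending on $\eps$. Some point $T^{-k}0$ with $0\le k<k_0$ is within $O(s)$ of $\Re\zeta$. By (P2), a bubble contains a round disk of radius $\asymp s$ inside $D(0,s/2)$. We may assume $\delta<\kappa/2$. Then the pull-back of $D(0,s)$ to $T^{-k}0$ is univalent and uniformly quasiconformal, and Lemma \ref{small} applies to it. The pull-back of the round disk contains the required ball.
\end{proof}

\begin{lem}\label{schwarz}
Fix $A,R\ge1$ and $\eps>0$, and let $s$ be small depending on them. Let $j\le A/s$, and let $\zeta_0,\dots,\zeta_j\in\HH$ satisfy $F(\zeta_{i+1})=\zeta_i$ and $|\zeta_i-x_i|\le As$.
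\begin{itemize}
\item[(I)] The branch of $F^{-i}$ taking $\zeta_0$ to $\zeta_i$ extends univalently to the $\rho$-ball of radius $R$ about $\zeta_0$, and is $2$-Lipschitz there.
\item[(II)] If $\Im\zeta_j\ge\eps/j$, then the $\rho$-norm of the derivative of the branch of $F^{-j}$ at $\zeta_0$ is at most $\lambda<1$. The constant $\lambda$ depends on $\eps$, but not on $A$ or $R$.
\end{itemize}
\end{lem}

\begin{proof}
The hyperbolic density of $D^+(0,1)$ is that of $\HH$ multiplied by $|1-u^2|/(1-|u|^2)$. By the Schwarz Lemma, a step branch thus has $\rho$-norm at most $1+C|\chi(\zeta)-\chi(x_i)|^2$ at a point $\zeta$ near $x_i$.

The ball of radius $2R$ about $\zeta_i$ lies in $D(x_i,A's)$, where $A'=A'(A,R)$. The intervals $\chi((x_i-A's,x_i+A's))$, $i\le j$, overlap modulo $\ZZ$ with multiplicity bounded in terms of $A$ and $A'$. Hence the sum of the squares of their lengths tends to $0$ with $s$. The product of the norms is then less than $2$, and (I) follows by induction on $i$.

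For (II), Lemma \ref{bubble} gives a point $\zeta'$ within distance $R_0$ of $\zeta_j$ which enters $\LL$ in at most $j$ steps. Our branch omits $\zeta'$. By (I) we may assume it is defined on a ball of any prescribed radius $R_1$. At $\zeta_j$, the hyperbolic metric of $\HH\setminus\{\zeta'\}$ exceeds $\rho$ by a factor $\nu=\nu(R_0)>1$ or more. So the norm is at most $\coth(R_1/2)/\nu$. Choose $R_1$ large depending on $\nu$.
\end{proof}

\head{Complex bounds.}
Suppose that none of $x_0,\dots,x_{i-1}$ equals $T0$. Let $G_i$ be the composition of the step branches that are real at $x_0,\dots,x_{i-1}$. We call it the branch of $F^{-i}$ {\it anchored} at $x$.

\begin{lem}\label{large}
For every $L$ there is $A=A(L)$ such that for all $j$ large depending on $L$, and all $i\le j$,
$$G_i(D^+(x,L/j))\subset D(x_i,A/j)\quad\text{and}\quad W_i(x,L/j)\subset D(x_i,A/j).$$
\end{lem}

\begin{proof}
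We prove the first inclusion by induction on $i$. For large $j$, the inductive hypothesis guarantees that the next step branch can be applied. The points $a_k=G_k(x+i\delta/2j)$ lie within $O(1/j)$ of $x_k$ and have height $\asymp1/j$, by Lemma \ref{small}.

Let $w\in D^+(x,L/j)$ and $w_k=G_k(w)$. While $\Im w_k<\delta/j$, the estimate \eqref{forward} keeps $w_k$ within $M\delta/j$ of $T^{-k}w$. Let $k$ be the first moment at which $\Im w_k\ge\delta/j$. By (P1), $|w_k-x_k|=O((L+1)/j)$. So $w_k$ is within a $\rho$-distance $R(L)$ of $a_k$. From then on both points are moved by the same step branches. By Lemma \ref{schwarz}(I) they stay within distance $2R(L)$, which proves the first inclusion.

The domain $W_i$ contains $T0$ for at most $1+2L/\kappa$ values of $i<j$. At each such moment (P1) multiplies our bound by $M$. Between these moments the pull-back is univalent. It translates $W_i\cap\LL$, and it moves the connected set $W_i\cap\HH$ by the branch anchored at $x_i$. So a bounded number of applications of the first inclusion gives the second.
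\end{proof}

\begin{prop}\label{bounds}
Let $\eps>0$, let $L$ be large depending on $\eps$, and let $j=q_n$ be large depending on $L$. Then the branch $G_j$ anchored at $0$ maps $D^+(0,L/j)$ into $D(0,\eps L/j)$.
\end{prop}

\begin{proof}
No constant in this proof depends on $L$. By Lemma \ref{large}, and because $|x_j|\le C/j$, it suffices to find $L_0(\eps)$ such that $|G_j(w)|\le\eps|w|$ whenever $L_0/j\le|w|<L/j$. Put $s=|w|$ and $w_k=G_k(w)$. Choose $j_1\asymp1/s$ so that every interval of length $s/4$ contains a critical value of age at most $j_1$. For large $L_0$ we have $j_1\le j$.

We claim that $\Im w_k\ge cs$ for some $k\le j_1$, where $c>0$ is a small constant. Suppose not. Then $|\Re w|\ge s/2$, and by \eqref{forward} each $w_k$ with $k\le j_1$ is within $O(cs)$ of $y_k=T^{-k}(\Re w)$. There is $k<j_1$ such that $T0$ lies between $x_k$ and $y_k$, at a distance at least $s/8$ from $y_k$. By (P1), $w_{k+1}$ lies in the univalent pull-back $W_1(y_k,s/8)$. So the step branch taking $w_k$ to $w_{k+1}$ is real at $y_k$ as well as at $x_k$. This contradicts (P3), and proves the claim.

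Parametrize the $\rho$-geodesic ending at $0$ by $b(t)=\chi^{-1}(ie^t\chi(1/j))$, and define $t$ by $e^t\chi(1/j)=|\chi(w)|$. Then $|b(t)|\asymp\Im b(t)\asymp s$. Take $k$ as in the claim. By Lemma \ref{large} applied with $j_1$, and by \eqref{forward}, both $w_k$ and $G_k(b(t))$ lie within $O(s)$ of $x_k$ and have height $\asymp s$. Their $\rho$-distance is therefore bounded. By Lemma \ref{schwarz}(I), so is the distance between $G_j(w)$ and $G_j(b(t))$.

By \eqref{forward}, the curve $G_j(b([0,t]))$ lies above a height $\asymp1/j$. Lemma \ref{schwarz}(II) bounds its length by $\lambda t$, with $\lambda<1$. Finally, $G_j(b(0))$ is at a bounded distance from $b(0)$. So $G_j(w)$ is within distance $\lambda t+C$ of $b(0)$, and
$$|\chi(G_jw)|\le e^{\lambda t+C}\chi(1/j)=e^{C-(1-\lambda)t}|\chi(w)|.$$
Since $\chi$ is quasisymmetric, $t$ is large when $L_0$ is large, and then $|G_j(w)|\le\eps|w|$.
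\end{proof}

\head{Deep points.}
For $0<a\le\eta$ let $E_a$ be the open set of points whose orbit enters the interior of $\LL$ and stays below the height $a$ until then.

\begin{lem}\label{deep}
For each $a$ we have $\area(D(x,s)\setminus E_a)=o(s^2)$ as $s\to0$, uniformly in $x\in\RR$ and $f\in\cS(K)$. Also, there is $a_0>0$ such that every point whose entire orbit lies in $\{0<\Im\zeta<a_0\}$ belongs to $\bar E_\eta$.
\end{lem}

\begin{proof}
Fix $a_1$ much smaller than $a$. Given $\zeta=\zeta^0$, define
$$\zeta^{k+1}=F^{j_k}(\zeta^k),\qquad j_k=\lfloor\delta/\Im\zeta^k\rfloor,$$
for as long as $0<\Im\zeta^k<a_1$. By \eqref{forward} the height grows by a bounded factor at each stage. Preimages of $\RR$ have zero area. So for almost every $\zeta\in D(x,s)\setminus E_a$ there are at least $m\asymp\log(a_1/s)$ stages.

Take $R_0$ from Lemma \ref{bubble} for $\eps=\delta/2$. By Lemma \ref{schwarz}(I), the branch taking $\zeta^{k+1}$ to $\zeta^k$ is defined on the $\rho$-ball of radius $2R_0$, provided $a_1$ is small. Its values there have height $\asymp1/j_k$. So by part (II) it contracts this ball by a definite factor $\lambda<1$.

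The compositions of these branches are therefore univalent on the balls of radius $2R_0$ about the points $\zeta^k$, and their derivatives at the centers decrease by the factor $\lambda$ or more at each stage. Pull back the small balls of Lemma \ref{bubble} and apply the Koebe theorem. We obtain round disks $D_k\subset E_a$ of radii $r_k=O(s)$, at distance $O(r_k)$ from $\zeta$, such that $r_{k+i}\le C\lambda_1^ir_k$ for some $\lambda_1<1$. If there are infinitely many stages, then $r_k\to0$. This proves the second statement.

Decompose $E_a$ into Whitney squares. Since $\zeta\notin E_a$, the square containing the center of $D_k$ has side $\asymp r_k$. Hence $\zeta$ belongs to the $C$-fold enlargements of at least $m/C$ different Whitney squares, all contained in $D(x,Cs)$. Integrating over $\zeta$ gives $m\cdot\area(D(x,s)\setminus E_a)=O(s^2)$.
\end{proof}

\head{Rigidity of Siegel maps.}

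\begin{thm}\label{hybrid}
For every $K$ there are $K'$ and $r>0$ with the following property. Any $f,\tl f\in\cS(K)$ with the same rotation number are conjugate in the $r$-neighborhood of $\bar\Delta_f$ by a $K'$-quasiconformal homeomorphism $h$ of $\CC$, equal to $\phi_{\tl f}\circ\phi_f^{-1}$ on $\bar\Delta_f$.
\end{thm}

\begin{proof}
We construct the conjugacy between the model maps $F$ and $\tl F$. It will be the identity on $\LL$. Dilatations are measured in the conformal structures of $f$ and $\tl f$.

{\it Wings.} Let $q=q_n$, $q'=q_{n+1}$ and $V=D^+(0,L/q)$. Let $Y_1=G_q(V)$ and $Y_d=G_{q'}(V)$, where the branches are anchored at $0$. By (P3), the closures of these domains meet $\RR$ in two intervals with endpoint $0$. These intervals are gaps between consecutive critical points of $F^q$ and of $F^{q'}$. They lie on opposite sides of $0$ and have lengths $l_{n-1}+l_n$ and $l_n+l_{n+1}$. So $Y_1$ and $Y_d$ lie in the two outer lakes. Let $Y_2,\dots,Y_{d-1}$ be the images of $Y_1$ in the other lakes under the deck transformations.

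We call the $Y_i$ {\it wings}. The last is mapped homeomorphically onto $V$ by $F^{q'}$, and the others by $F^q$. Their closures are closed Jordan domains which meet one another only at $0$. Using Proposition \ref{bounds} and (P2), fix $L$ and then $n$, depending only on $K$, so that the wings of both maps lie in $D(0,L/2q)$. By Lemma \ref{large} we may also assume that the orbits of the wings stay below the height $a_0$ until they return to $V$.

{\it The initial map.} The maps $F$ and $\tl F$ agree on $\LL$. By (P1), we can lift the identity of $D(0,2L/q)$ one step at a time to a homeomorphism $W_q(0,2L/q)\to\tl W_q(0,2L/q)$ which is the identity on $\LL$. We do the same for $q'$. Near $0$ the two lifts agree on the closed bubbles, where both equal the one-step lift. Use the second lift near $\bar Y_d$ and the first near the other wings; near $0$, use the second on the lake of $Y_d$ and the first elsewhere. This defines a quasiconformal embedding $\hat H$ of a neighborhood of $\bigcup\bar Y_i$, which takes wings to wings.

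The set $\LL\cup\bigcup\bar Y_i$ has connected complement. So there is a smooth crosscut $\Gamma$ of $V$, with endpoints on the diameter, which encloses the wings together with a region $V_0$ whose closure lies in the domain of $\hat H$. Set $H_0=\hat H$ on $V_0$ and $H_0=\mathrm{id}$ outside $V$. The resulting map on the boundary of the quasidisk $V\setminus\bar V_0$ is injective, and near each point it is the restriction of a quasiconformal map. So it is quasisymmetric, and $H_0$ extends quasiconformally to $V\setminus\bar V_0$.

The dilatation of $H_0$ can be bounded in terms of $K$. Indeed, along a convergent sequence of pairs $(f,\tl f)$ the numbers $q$ and $q'$ stabilize, and the wings and the lifts converge. The crosscut chosen for the limit pair then serves all late terms, with bounded quasisymmetry constants.

{\it The pull-back argument.} On each wing define $H_{k+1}$ as the lift of $H_k|_V$ by the corresponding iterates of $F$ and $\tl F$. Elsewhere put $H_{k+1}=H_k$. Since $H_k$ is the identity on $\partial V$, the two definitions match. By the Bers--Rickman gluing lemma the dilatation does not grow.

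The sequence $H_k$ stabilizes at each point which eventually leaves the wings. Such points are dense, by the second statement of Lemma \ref{deep}. Hence $H_k$ converges to a quasiconformal map $H$ which conjugates the return maps on the wings.

{\it Spreading.} Let $I$ be the interval between $T^q0$ and $T^{q'}0$. For $x\in\RR$ and $k\ge0$ with $T^kx\in I$, let $H_{x,k}$ be the germ at $x$ of the lift $\tl F^{-k}\circ H\circ F^k$ which is the identity on $\LL$. The first return time $t(y)$ to $I$ equals $q$ on the side of $Y_1$ and $q'$ on the side of $Y_d$. For $y\in I\setminus\{0\}$, the wing and $\LL$ together fill a neighborhood of $y$. So $H_{y,t(y)}=H$ near $y$.

Applied at the endpoints of $I$, this gives $H_{0,q}=H_{0,q+q'}=H_{0,q'}$. On each lake and bubble at $0$, the map $H$ agrees with one of these germs. Thus $H_{0,q}=H_{0,q'}=H$ as well.

It follows that $H_{x,k}$ does not depend on $k$. These germs define a conjugacy between $F$ and $\tl F$ near $\RR/\ZZ$, with the same dilatation bound as $H$. Only boundedly many iterates are needed to cover the circle. So by compactness the conjugacy is defined and injective in a neighborhood of definite size. Restrict it to a smaller neighborhood and extend it quasiconformally to the plane.
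\end{proof}

Let $S\phi$ denote the Schwarzian derivative. For two Siegel maps put
$$\varrho(f,\tl f)=\sup_{\DD}|\phi_f-\phi_{\tl f}|+\sup_{w\in\DD}\,(1-|w|^2)^2\,|S\phi_f(w)-S\phi_{\tl f}(w)|.$$

\begin{cor}\label{cont}
Let $f_m,\tl f_m\in\cS(K)$ have equal rotation numbers, and suppose $f_m-\tl f_m\to0$ uniformly near the origin. Then $\varrho(f_m,\tl f_m)\to0$.
\end{cor}

\begin{proof}
Along any subsequence on which both sequences converge, the limits have the same germ at $0$, and hence the same linearizer. So $\phi_{f_m}-\phi_{\tl f_m}\to0$ uniformly on $\DD$, and the Schwarzians are close on compact subsets.

The conjugacy $h$ of Theorem \ref{hybrid} is conformal on $\Pi(E_a)$ for a definite $a>0$. Rescale $h$ affinely on a small disk centered on $\partial\Delta$. By Lemma \ref{deep}, its Beltrami coefficient tends to $0$ in measure as the radius shrinks. So the normalized rescalings tend to the identity, uniformly in the center and in $m$. It follows that $|Sh(z)|\operatorname{dist}(z,\partial\Delta)^2\to0$ uniformly as $z\to\partial\Delta$ from inside. Now
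$$S\phi_{\tl f}-S\phi_f=(Sh\circ\phi_f)\,(\phi_f')^2,$$
and the Koebe theorem makes the second term of $\varrho$ uniformly small near $\partial\DD$.
\end{proof}

\head{Cylinder renormalization.}
We follow \cite{Ya2}, except that we attach the outer end of the cylinder abstractly instead of looking for an embedded crescent. Let $f\in\cS(K)$, and let $N$ be a large even number. Put $q=q_{N-1}$, $q'=q_N$, $l=l_{N-1}$ and $\theta'=[a_{N+1},a_{N+2},\dots]$. Modulo $\ZZ$,
$$T^q(\zeta)=\zeta+l,\qquad T^{q'}(\zeta)=\zeta-\theta'l.$$

Let $V=D^+(0,L/q)$, and let $G:V\to V\cap D(0,L/2q)$ be the branch of $F^{-q}$ anchored at $0$. Its image lies in the leftmost lake. The continuous extension of $G$ to $\bar V$ has a fixed point $\beta$. By \eqref{forward}, $\Im\beta\asymp l$. The map $G$ is holomorphic in the conformal structure of $f$, and it is not onto. So $\beta$ attracts all of $V$, and there is a univalent Koenigs function $\cL:V\to\CC$ with $\cL\circ G=\mu\cL$ and $0<|\mu|<1$.

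The critical values of age at most $q$ nearest to $0$ are $l$ and $-l_{N-2}$. So $G$ extends univalently to a disk of radius $\asymp l$ about $l/2$, and equals $\zeta-l$ on $\LL$. Fix a small constant $c>0$. By Lemma \ref{small} and quasiconformal interpolation, there is a uniformly quasiconformal map $\xi$ which equals $G(\zeta+l)$ on $D(-l/2,2cl)$ and is the identity on $\LL$ and outside $D(-l/2,Ccl)$. Set
$$S=\xi(\{|\Re\zeta|\le l/2,\ \Im\zeta\le cl\}),\qquad S^+=S\cap\HH.$$
The map $G$ takes the right side of $S$ to the left side. Write $S/G$ for the result of gluing these sides.

Choose a branch of $\log\cL$ on $S^+$. The difference $\log\cL\circ G-\log\cL$ on the right side is a constant $\nu$, with $e^\nu=\mu$. The function $\Phi=\nu^{-1}\log\cL$ induces a map $S^+/G\to\CC/\ZZ$, and this map is injective. Indeed, if $\Phi(z_1)-\Phi(z_2)=k\ge0$, then $z_1=G^k(z_2)$. By \eqref{forward}, the point $F^q(z_1)$ is within $O(cl)$ of the interval $[l/2,3l/2]$. If $k\ge2$, this puts a point of $G(V)$ in the rightmost lake, which is impossible. If $k=1$, the two points lie on the sides of $S$ and are glued.

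Thus $\Phi(S^+/G)$ is an essential annulus in $\CC/\ZZ$. Attach to $S/G$, by means of $\Phi$, the half-cylinder which lies beyond the top of this annulus. Both ends of the resulting surface are punctures. Let $\Psi$ map it conformally onto $\CC^*$, taking the lower end to $0$ and the point $\zeta=0$ to $1$. The surface depends only on $f$ and $N$. Indeed, $G$ is determined by $f$, the function $\cL$ is determined by $G$ up to a factor, and all choices of $S$ give the same quotient near the Siegel disk.

Extend $\Psi$ across the sides of $S$ by the rule $\Psi\circ G=\Psi$. The first return times of $T$ to $[-l/2,l/2)$ are $q'$ and $q'+q$. Let $S_0$ be the part of $S$ below the height $c'l$, where $c'$ is a constant much smaller than $c$. For $\zeta\in S_0$ put
\begin{equation}\label{return}
\cR_Nf(\Psi(\zeta))=\Psi(F^t(\zeta)),
\end{equation}
where $t$ is the return time of a nearby point of that interval. By \eqref{forward} the right-hand side is defined. Since $F^q$ is the inverse of $G$ near the sides, the two choices of $t$ agree where both apply, and the formula respects the gluing. By Lemma \ref{small}, the only critical point in $S_0$ is $\zeta=0$, and its local degree is $d$.

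So $\cR_Nf$, the {\it cylinder renormalization of order $N$}, is a Siegel map with rotation number $\theta'$. Its linearizer is given by $e^{-2\pi i\zeta/l}\mapsto\Psi(\xi(\zeta))$. This formula extends the linearizer to a uniformly quasiconformal embedding of $D(0,e^{2\pi c})$ in $\CC$, fixing $0$ and $1$. In particular, by Theorem \ref{DG} there are $K_0$ and $r_0\le1/K_0$, depending only on $d$ and $B$, such that for all large $N$
\begin{equation}\label{beau}
\cR_NP_\theta\in\cS(K_0),
\end{equation}
and \eqref{return} defines this map in the $2r_0$-neighborhood of its Siegel disk.

\begin{prop}\label{conv}
For every $K$ and $\eps>0$ the following holds for all large even $N$. If $f\in\cS(K)$ has rotation number $\theta$, then $\cR_Nf$ extends, as a return map, to the $r_0$-neighborhood of the Siegel disk of $\cR_NP_\theta$. On this neighborhood $|\cR_Nf-\cR_NP_\theta|<\eps$.
\end{prop}

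\begin{proof}
Let $h$ be the conjugacy from $P_\theta$ to $f$ given by Theorem \ref{hybrid}. For large $N$, all orbits used in the construction for $P_\theta$ lie where $h$ is a conjugacy. So we may construct $\cR_Nf$ from the images of $V$, $S$ and $S_0$ under $h$.

In the Koenigs coordinates, $h$ extends to a $K'$-quasiconformal map of $\CC$ conjugating the two linear maps. Taking logarithms, we get a map of the cylinders $\CC/\ZZ$. So $h$ induces a $K'$-quasiconformal homeomorphism $\hat h$ of $\CC$ which fixes $0$ and $1$ and conjugates $\cR_NP_\theta$ to $\cR_Nf$ on $\Psi(S_0)$. It remains to show that $\hat h\to\mathrm{id}$ along any sequence of maps and orders with $N\to\infty$.

Rescale the plane of $P_\theta$ at the critical point so that $\Pi(V)$ has diameter $1$. By Lemma \ref{deep}, the Beltrami coefficient of $h$ tends to $0$ in measure on compact sets. Hence that of $\hat h$ tends to $0$ in measure on $\Psi(S)$, because $\Psi\circ\xi$ is uniformly quasiconformal.

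For the attached half-cylinder, pass to a subsequence along which the rescaled domains and the maps $G$ converge. The limit of $G$ is univalent and not onto. It has an interior fixed point, because $\Im\beta\asymp l$ and $|\beta|\le L/2q$. So $\mu$, $\nu$ and the normalized functions $\cL$ and $\Phi$ converge, and the limit of $\mu$ lies in $\DD\setminus\{0\}$. In the coordinate $\Phi$, the Beltrami coefficient is the lift of its restriction to a fundamental annulus about $\beta$. It therefore tends to $0$ in measure on compact subsets of $\CC/\ZZ$.

On the half-cylinder the maps $\Psi\circ\Phi^{-1}$ omit $0$, $1$ and $\infty$, so their spherical derivatives are locally bounded. A small neighborhood of the end has a small image, since an annulus of large modulus separates it from $0$ and $1$. Thus the Beltrami coefficient of $\hat h$ tends to $0$ in spherical measure, and $\hat h\to\mathrm{id}$.
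\end{proof}

\begin{prop}\label{analytic}
Let $N$ be large depending on $K$ and $r>0$. Let $f\in\cS(K)\cap\bC_U$, where $U$ contains the $r$-neighborhood of $\bar\Delta_f$. Let $U'\supset\bar\Delta_{\cR_Nf}$ be a domain compactly contained in the neighborhood of Proposition \ref{conv}. Then $\cR_N$ extends to a compact analytic operator from a neighborhood of $f$ in $\bC_U$ to $\bC_{U'}$. The extension agrees with \eqref{return} on the maps of $\cS(K)$ in this neighborhood. It takes the multiplier $e^{2\pi i\alpha}$, with $\alpha$ near $\theta$, to $e^{2\pi i\alpha'}$, where
\begin{equation}\label{mult}
\alpha'=\frac{q_N\alpha-p_N}{p_{N-1}-q_{N-1}\alpha}.
\end{equation}
\end{prop}

\begin{proof}
We regard $S$ and $V$ as subsets of the dynamical plane of $f$, and use the coordinate $\log z$. For large $N$ all relevant orbits lie in a compact subset of $U$. For $g$ near $f$, the branch $G$ persists as a branch $G_g$ of $g^{-q}$ in a uniform neighborhood of the right side of $S$. It also persists near the closure of the $G$-orbit of the top of $S$, which is a compact subset of $V$. Hence the fixed point and the Koenigs function persist. We obtain a function $\Phi_g$ near the top of $S$, depending holomorphically on $g$.

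Define a map $k_g$ near $S$ as follows.
\begin{itemize}
\item Near the top, $k_g=\Phi_g^{-1}\circ\Phi_f$.
\item Near the right side, interpolate between this map and the identity with a fixed cut-off function.
\item Near the left side, $k_g=G_g\circ k_g\circ G_f^{-1}$. This is consistent with the definition near the top.
\item Elsewhere, interpolate with a fixed partition of unity with bounded gradient, keeping $k_g=\mathrm{id}$ near $z=1$.
\end{itemize}
Then $k_g$ is uniformly $C^1$-close to the identity and holomorphic in $g$. Its Beltrami coefficient is small, is holomorphic in $g$, descends to $S/G$, and vanishes near the top. Transfer it by $\Psi_f$, extend it by zero, and let $w_g$ be the solution of the Beltrami equation fixing $0$, $1$ and $\infty$.

The map $\Psi_g=w_g\circ\Psi_f\circ k_g^{-1}$ uniformizes the cylinder built from $k_g(S)$, $G_g$ and $\Phi_g$. It is holomorphic in $z$, and both $k_g(z)$ and $\Psi_g(k_g(z))$ are holomorphic in $g$. By the chain rule, $\Psi_g(z)$ is holomorphic in $g$.

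Define $\cR_Ng$ by $\Psi_g(z)\mapsto\Psi_g(g^t(z))$, as in \eqref{return}. For $g$ near $f$ this map is holomorphic and uniformly bounded on a fixed domain compactly containing $U'$, the singularity at $0$ being removable. It depends holomorphically on $g$. This gives analyticity and compactness. If $g\in\cS(K)$ is near $f$, then $\phi_g$ is near $\phi_f$ by compactness. So $G_g$ is the anchored branch for $g$, and we have built the same cylinder as before.

If $\alpha$ is real and Diophantine, then $g$ is linearizable near $0$, and \eqref{mult} is the formula for the return map of a rotation. The general case follows by the identity theorem.
\end{proof}

\section{Stability of Siegel maps}

Theorem \ref{stab0} follows from the next statement, together with Theorem \ref{hybrid} and Corollary \ref{cont}.

\begin{thm}\label{stab}
For every $K$ and $r\in(0,1/K]$ there are $\eps>0$ and $K_1$ with the following property. Let $f\in\cS(K)$, and let $U$ be the $r$-neighborhood of $\bar\Delta_f$. If $g\in\bC_U$ satisfies $g'(0)=f'(0)$ and $\|g-f\|<\eps$, then $g\in\cS(K_1)$, and $\bar\Delta_g$ lies in the $r/2$-neighborhood of $\bar\Delta_f$.
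\end{thm}

\head{The choice of constants.}
Using the quasiconformal extension of $\phi_f$, choose a closed Jordan domain $X$ which lies in the $r/2$-neighborhood of $\bar\Delta_f$ and contains its $r'$-neighborhood, where $r'=r'(K,r)$. Let $\bB(f,r)$ be the set of maps $g$, holomorphic near $X$, such that
$$g(0)=0,\quad g'(0)=f'(0),\quad g'(1)=\dots=g^{(d-1)}(1)=0,\quad\sup_X|g-f|<\eps.$$
This set is convex. Polynomials are dense in it by Runge's theorem, since the linear conditions can be restored by adding a small polynomial of fixed degree.

By Ahlfors' theorem \cite{Ah}, there is $b=b(K,r)\in(0,r'/4)$ such that $\varrho(f,g)\le b$ implies that $\phi_g$ has a uniformly quasiconformal extension to the sphere. Since $\Delta_g$ is then uniformly bounded, the extension can be made to fix $\infty$. Call $g\in\bB(f,r)$ {\it good} if it is a Siegel map and $\varrho(f,g)\le b$.

For small $\eps$, the Hurwitz theorem shows that $1$ is the only critical point of $g$ in the $r'/2$-neighborhood of $\bar\Delta_f$, and that its local degree is exactly $d$. So all good maps lie in a class $\cS(K_1)$, with $K_1=K_1(K,r)\geq K$. Applying Corollary \ref{cont} to this class, we decrease $\eps=\eps(K,r)$ so that
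\begin{equation}\label{improve}
\text{every good map satisfies }\ \varrho(f,g)<b/2.
\end{equation}
By compactness of $\cS(K_1)$ and Corollary \ref{cont}, the good maps form a closed subset of $\bB(f,r)$. We have to show that all maps in $\bB(f,r)$ are good.

\begin{lem}\label{one}
If $\bB(f,r)$ contains one good polynomial, then all its elements are good.
\end{lem}

\begin{proof}
Let $p$ be a good polynomial, and let $p_m\to p$ be polynomials of bounded degree in $\bB(f,r)$. We show that $p_m$ is good for large $m$.

Let $\phi_m$ be a Riemann map from $\DD$ onto the Siegel disk $\Delta_m$ of $p_m$, with $\phi_m(0)=0$. The numbers $|\phi_m'(0)|$ are bounded below by Siegel's theorem. They are bounded above by the Koebe theorem, because $1\notin\Delta_m$. By Theorem \ref{SZ}, the maps $\phi_m$ have uniformly quasiconformal extensions to the sphere. So along a subsequence these extensions converge to a homeomorphism $\phi$.

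The map $\phi|_\DD$ linearizes $p$, so $\phi(\DD)$ is an invariant subdisk of $\Delta_p$. By Theorem \ref{SZ}, each $\partial\Delta_m$ contains a critical point of $p_m$. Hence $\phi(\partial\DD)$ contains a critical point of $p$, and therefore $\phi(\DD)=\Delta_p$.

Thus $\bar\Delta_m\to\bar\Delta_p$. The only critical point of $p_m$ near $\bar\Delta_p$ is $1$, so $1\in\partial\Delta_m$. It follows that for large $m$ the $p_m$ are Siegel maps in some class $\cS(K_2)$. Although $K_2$ may depend on the degree, Corollary \ref{cont} still gives $\varrho(p,p_m)\to0$. By \eqref{improve}, $p_m$ is good for large $m$.

Consequently, on the segment joining $p$ to any other polynomial in $\bB(f,r)$, the good maps form an open and closed set. So all polynomials in $\bB(f,r)$ are good. They are dense, and the set of good maps is closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Call a Siegel map $f$ {\it approximable} if it is the uniform limit, in some neighborhood of $\bar\Delta_f$, of polynomials which have the same multiplier and belong to a single class $\cS(K')$.

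Suppose that $f\in\cS(K)$ is approximable. For a sufficiently small $r_1\le r$, the approximating polynomials eventually lie in $\bB(f,r_1)$, and they are good by Corollary \ref{cont}. By Lemma \ref{one}, all of $\bB(f,r_1)$ is good. Now take polynomials in $\bB(f,r)$ which converge to $f$ on $X$. They eventually lie in $\bB(f,r_1)$, hence in a single class. By Corollary \ref{cont} they are eventually good in $\bB(f,r)$ as well. Applying Lemma \ref{one} again, we obtain:
\begin{equation}\label{prop}
\text{if $f$ is approximable, then all maps in $\bB(f,r)$ are good and approximable.}
\end{equation}

It remains to prove that every Siegel map $f$ is approximable. Let $h$ be the conjugacy from $P_\theta$ to $f$ given by Theorem \ref{hybrid}, and let $\mu_h$ be its Beltrami coefficient. For $s\in[0,1]$ let $h_s$ be the quasiconformal map with coefficient $s\mu_h$ fixing $0$, $1$ and $\infty$. The coefficient $\mu_h$ vanishes in the Siegel disk and is $P_\theta$-invariant near its closure. So the maps $f_s=h_s\circ P_\theta\circ h_s^{-1}$ form a continuous path from $P_\theta$ to $f$ within a single class $\cS(K'')$.

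Fix $r\le1/K''$. The radius $\eps(K'',r)$ does not depend on $s$, so $f_{s'}\in\bB(f_s,r)$ whenever $|s-s'|$ is less than a fixed positive number. The polynomial $f_0=P_\theta$ is approximable. Finitely many applications of \eqref{prop} show that $f_1=f$ is too.
\end{proof}

\section{Proof of the main theorem}

\noindent{\bf The definition of $\cren$ and the existence of the horseshoe.}
We fix the constants in the following order. Take $K_0$ and $r_0$ from \eqref{beau}. Let $\eps_0$ and $K_*$ be given by Theorem \ref{stab} for $K_0$ and $r_0/4$, and increase $K_*$ so that $K_*\ge K_P$. None of these depends on $N$. Then choose an even $N$ so large that Proposition \ref{conv} holds for $K_*$ and $\eps_0/10$, and Proposition \ref{analytic} holds for $K_*$ and $r_0/8$. Set $\cren=\cR_N$.

The maps $g_\theta=\cren P_\theta\in\cS(K_0)$ depend continuously on $\theta\in\Theta$ by Proposition \ref{analytic}. By compactness of $\cS(K_0)$, so do their closed Siegel disks. Partition $\Theta$ into finitely many clopen sets $\omega$. We require that on each of them the first $N$ partial quotients are constant, and that the disks vary by less than $r_0/4$ in the Hausdorff metric. Let $U_\omega$ be the $r_0/2$-neighborhood of one of these disks, and let $\bC$ be the disjoint union of the spaces $\bC_{U_\omega}$. When $f$ has rotation number $\theta\in\omega$, we regard $\cren f$ as an element of $\bC_{U_\omega}$.

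As before, $\theta'$ denotes $\theta$ with its first $N$ partial quotients deleted. For $\theta\in\omega$ and $0<t\le1$ put
$$\bB_\theta(t)=\{f\in\bC_{U_\omega}:\ f'(0)=e^{2\pi i\theta'},\ \|f-g_\theta\|<t\eps_0\}.$$
By Theorem \ref{stab}, $\bB_\theta(1)\subset\cS(K_*)$. By Proposition \ref{conv}, every map in $\cS(K_*)$ with rotation number $\theta$ is sent by $\cren$ into $\bB_\theta(1/10)$. In particular,
$$\cren:\bB_\theta(1)\to\bB_{\theta'}(1/10),$$
and this map is holomorphic by Proposition \ref{analytic}. The Cauchy estimate now gives
\begin{equation}\label{contr}
\|D\cren(f)v\|\le\tfrac15\|v\|\qquad\text{for }f\in\bB_\theta(1/2)\text{ and }v'(0)=0.
\end{equation}
So $\cren$ contracts distances in the convex set $\bB_\theta(1/2)$ by the factor $1/5$.

Given $x\in\Sigma$, let $\theta_k=\theta(\sigma^{kN}x)$ for $k\in\ZZ$, so that $\theta_{k+1}=\theta_k'$. By \eqref{contr} there is exactly one sequence $f_k\in\bB_{\theta_{k-1}}(1/2)$ with $\cren f_k=f_{k+1}$. Set
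$$f_x=f_0=\lim_{k\to\infty}\cren^k\,g_{\theta_{-k-1}}.$$
The convergence is uniform in $x$, so $f_x$ is continuous in $x$. Statement (I) and the relation $\cren f_x=f_{\sigma^Nx}$ are immediate. The rotation numbers along a bi-infinite orbit in $\Lambda$ determine a sequence $x$, and the uniqueness above identifies the orbit with that of $f_x$. This proves (II).

If $f\in\cS(K_*)$ has rotation number $\theta=\theta(x)$, then $\cren f$ and $\cren f_x$ both lie in $\bB_\theta(1/10)$. By \eqref{contr}, their orbits approach each other at the rate $5^{-k}$. This applies to $P_\theta$. For an arbitrary Siegel map $f$, Proposition \ref{conv} and Theorem \ref{stab} show that $\cR_{N'}f\in\cS(K_*)$ for all large even $N'$. This proves (III).

For each $f\in\Lambda$, Proposition \ref{analytic} gives an extension of $\cren$ to a ball about $f$. We take these balls so small that each meets the multipliers of only one of the sets $\omega$. Two extensions defined near a point $f\in\Lambda$ agree on all nearby maps of $\cS(K_*)$. Since $g_\theta$ is continuous in $\theta$, these include all maps near $f$ whose rotation number lies in $\Theta$. The set $\Theta$ has no isolated points, so the two extensions agree near $f$ by the identity theorem.

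Now halve the radii. If two of the halved balls meet, then one of the original balls contains the center of the other. The two extensions agree near that center, and hence on the convex intersection. So the extensions fit together on a neighborhood of $\Lambda$, which proves (IV).

\head{The expanding direction.}
For a tangent vector $v$ at $f_x$, let $m(v)=v'(0)/(2\pi if_x'(0))$ be the variation of the rotation number. Put $l(x)=|q_{N-1}\theta-p_{N-1}|$, where $\theta=\theta(x)$. We may assume that $l(x)\le1/2$. Differentiating \eqref{mult} gives
$$m(D\cren v)=l(x)^{-2}\,m(v).$$
So the hyperplanes $\ker m=\{v'(0)=0\}$ are invariant, and \eqref{contr} bounds the norm of $D\cren$ on them.

The vector $e_x=2\pi iP_{\theta(x)}$ satisfies $m(e_x)=1$. Hence
$$D\cren(f_x)\,e_x=l(x)^{-2}e_{\sigma^Nx}+b_x,$$
where $b_x\in\ker m$ is continuous in $x$. A field $u_x=e_x+w_x$ with $w_x\in\ker m$ satisfies the relation in (V) exactly when
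$$w_{\sigma^Nx}=l(x)^2\,\bigl(b_x+D\cren(f_x)\,w_x\bigr).$$
By \eqref{contr}, the right-hand side defines a contraction of the Banach space of continuous fields $w$. Its fixed point gives $u_x$. The norms $\|u_x\|$ are bounded above by continuity, and below because $m(u_x)=1$. This proves (V).

\head{The stable manifold.}
Let $g$ be near $f_x$ and have the same multiplier. Then $g\in\bB_{\theta_{-1}}(1/2)$. So $g$ is a Siegel map, it is hybrid equivalent to $f_x$ by Theorem \ref{hybrid}, and its orbit approaches that of $f_x$ at the rate $5^{-k}$.

Conversely, suppose the orbit of $g$ stays sufficiently close to that of $f_x$. By \eqref{mult}, the difference of their rotation numbers at least doubles at every step. Since it stays bounded, it is zero. This proves (VI), and completes the proof of Theorem \ref{main}.\qed

\end{document}
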